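\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PP}{\mathbf P}
\newcommand{\Int}{\operatorname{int}}

\title{A Power-Saving Bound for Equal Lengths of\\ Simple Closed Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ and $Y$ be closed hyperbolic surfaces of genus $g\ge2$. We prove that only $O(L^{6g-6-\delta})$ simple closed geodesics of length at most $L$ on $X$ share their length with a simple closed geodesic on $Y$ that is not their image under an isometry. The exponent $\delta>0$ depends only on $g$. The bound is uniform under dilation of $Y$, and it persists for lengths that are only very close. It follows that every such $X$ has $cL^{6g-6}+O(L^{6g-6-\delta})$ distinct simple lengths up to $L$, and that non-isometric surfaces have $O(L^{6g-6-\delta})$ of them in common. The proof places the coincidences on few linear maps in train-track coordinates. A rigidity theorem, uniform in the map and in the surfaces, then shows that a map not induced by an isometry contributes very little.
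\end{abstract}

\textbf{2020 Mathematics Subject Classification.}
Primary 57K20; Secondary 32G15, 37D40, 11P21.

\textbf{Keywords:}
simple length spectrum; multiplicities; train tracks; lattice point counting; spectral rigidity.

\section{Introduction}

Let $X$ be a closed orientable hyperbolic surface of genus $g\ge2$. Geodesics are unoriented, and isometries may reverse orientation. For $L\ge2$, put
\[
s_X(L)=\#\{\gamma:\ell_X(\gamma)\le L\},\qquad
d_X(L)=\#\{\ell_X(\gamma):\ell_X(\gamma)\le L\},
\]
where $\gamma$ runs over the simple closed geodesics. Mirzakhani \cite{Mir08} found the asymptotics of $s_X(L)$, and Eskin--Mirzakhani--Mohammadi \cite[Theorem~1.1]{EMM} proved that
\begin{equation}\label{eq:EMM}
s_X(L)=c_XL^{6g-6}+O_X(L^{6g-6-\delta_0}),\qquad c_X>0,\quad \delta_0=\delta_0(g)>0.
\end{equation}
Rivin conjectured that the number of simple closed geodesics of any one length is bounded in terms of the topology; see \cite{Schmutz,GMS}. This predicts that $d_X(L)$ also has order $L^{6g-6}$.

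McShane--Parlier \cite{MP} proved that all simple lengths are distinct outside a meagre subset of Teichm\"uller space, and that this subset is dense. Much less is known for a given surface. On the modular torus the sharp form of the question is the Markov uniqueness conjecture, and Doan--Li--Nguyen bound the multiplicity of a length $\ell$ there by $O((\log\ell)^2)$; see \cite[\S1]{GMS}. Gaster--Mart\'inez-Granado--Simon \cite{GMS} show that multiplicities can grow faster than any power of the Euler characteristic.

A related question, recorded in \cite[\S6]{BCK}, is whether the simple lengths determine the surface. The full length spectrum does not \cite{Vigneras,Sunada}. Baik--Choi--Kim \cite{BCK} gave a positive answer for generic surfaces; see also \cite{BLS}.

We treat both questions for arbitrary closed surfaces, with an error term of the same kind as in \eqref{eq:EMM}. Let $Y$ be a second closed hyperbolic surface of genus $g$, possibly equal to $X$, and let $\kappa\ge1$ and $\varepsilon>0$. Write $N_{X,Y}(L;\kappa,\varepsilon)$ for the number of simple closed geodesics $\gamma$ on $X$ with $\ell_X(\gamma)\le L$ such that
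\[
|\ell_X(\gamma)-\kappa\,\ell_Y(\gamma')|\le\exp(-L^\varepsilon)
\]
for some simple closed geodesic $\gamma'$ on $Y$ that is not the image of $\gamma$ under an isometry $X\to Y$.

\begin{theorem}\label{thm:main}
For every $g\ge2$ and $\varepsilon>0$ there is $\delta=\delta(g,\varepsilon)>0$ such that, for all closed orientable hyperbolic surfaces $X,Y$ of genus $g$,
\[
N_{X,Y}(L;\kappa,\varepsilon)\ll_{X,Y,\varepsilon}L^{6g-6-\delta},
\]
uniformly in $\kappa\ge1$ and $L\ge2$.
\end{theorem}

\begin{remark}[Unequal genera]
The theorem fails if $Y$ may have larger genus. If $Y\to X$ is a Riemannian double cover, every simple closed geodesic that lifts has a simple lift of the same length. These geodesics have positive lower density, since they are permuted by a finite-index subgroup of the mapping class group.
\end{remark}

Let $m_X$ be the order of the group of permutations of the simple closed geodesics induced by the isometries of $X$.

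\begin{corollary}\label{cor:main}
There is $\delta=\delta(g)>0$ with the following properties.
\begin{enumerate}[(i)]
\item For every $X$ of genus $g$,
\[
d_X(L)=\frac{c_X}{m_X}L^{6g-6}+O_X(L^{6g-6-\delta}).
\]
\item If $X,Y$ have genus $g$ and are not isometric, only $O_{X,Y}(L^{6g-6-\delta})$ numbers in $[0,L]$ are simple lengths of both.
\end{enumerate}
In particular, the set of simple lengths determines a closed orientable hyperbolic surface up to isometry.
\end{corollary}

As in the counting method of Bombieri--Pila and Pila--Wilkie \cite{BP,PW}, we cover the integer points of a transcendental locus by few algebraic pieces and then decide which pieces can be large. Here the pieces are linear, because length is exponentially close to a piecewise linear function with polynomially many pieces. This phenomenon goes back to Birman--Series \cite{BS}, McShane--Rivin \cite{MR} and Bonahon \cite{Bonahon}. The linear maps that arise vary with $L$ and have large denominators, so a power saving requires a rigidity theorem that is uniform in the map. We obtain one by matching the corners of the two length functions. We then recover a homeomorphism from the curve complex, in the manner of Ivanov \cite{Ivanov}.

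Section~\ref{sec:weights} contains two estimates for length in train-track coordinates. Section~\ref{sec:param} reduces the count to linear maps, Section~\ref{sec:rigidity} proves the rigidity theorem, and Section~\ref{sec:count} completes the proofs and ends with some remarks.

\section{Train-track weights}\label{sec:weights}

Fix a closed oriented surface $S$ of genus $g$, put $n=6g-6$, and regard $X,Y$ as metrics on $S$. A \emph{curve} is an isotopy class of essential simple closed curves. Length and the intersection number $i$ extend continuously to the space $\ML$ of measured laminations. Implied constants depend only on $g$ unless we say otherwise. Vectors in $\R^n$ are in \emph{general position} if any $n$ of them are independent.

Let $\tau$ be a complete train track with one switch, and let $C$ be its cone of nonnegative weights. We identify the span of $C$ with $\R^n$ so that the integral weights form $\Z^n$. Then $C$ embeds in $\ML$, its interior is open there, its integer points are the integral multicurves carried by $\tau$, and mapping classes act piecewise linearly \cite{PH}. Sums of points of $C$ are taken in $\R^n$. We use the following standard facts.

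\begin{enumerate}[(T1)]
\item Two multicurves $\mu,\nu\in C$ can be put in minimal position in a fibred neighbourhood of $\tau$, transversally to the ties. Smoothing the crossings transversally to the ties gives $\mu+\nu$. Indeed, lifted train paths that separate never meet again, so any bigon is swept out by ties and can be removed; compare \cite[Appendix~A]{Mir04}. If $i(\mu,\nu)=0$, then $\mu+\nu$ is therefore the union.
\item The Thurston form $\omega$ on $\R^n$ is alternating and nondegenerate \cite[\S3.2]{PH}. It counts the crossings in (T1) with signs, so $|\omega(\mu,\nu)|\ll i(\mu,\nu)$ on $C$.
\item On $C$ one has $|i(\lambda,\mu)-i(\lambda,\nu)|\ll|\lambda|\,|\mu-\nu|$; see \cite{Rees,LS}.
\item If $\mu\in\Int C$, $\nu\in\ML$ and $i(\mu,\nu)=0$, then $\nu\in C$. This holds because the union of $\mu$ with a small multiple of $\nu$ lies in $C$; compare the nesting lemma of \cite{MM}.
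\item Almost every $\mu\in C$ is maximal and uniquely ergodic \cite{Masur}. For such $\mu$, the function $i(\mu,\cdot)$ vanishes only at multiples of $\mu$.
\item There is a finite set $\mathcal C_0$ of nonseparating curves whose lengths determine a hyperbolic metric on $S$ up to isotopy.
\end{enumerate}
For (T6), apply the $9g-9$ theorem \cite[Theorem~10.7]{FM} to a pants decomposition by nonseparating curves. In the four-holed sphere around a pants curve, the two types of transversal have homology classes modulo $2$ whose sum is the class of that curve. So one type is nonseparating.

We choose $\tau$ once and for all by the following result. If $w$ is a mapping class and $w\tau$ is carried by $\tau$, switch to switch, then each branch $b$ is sent to a train path $w(b)$. Let $\|w\|$ be the greatest number of branches in these paths.

\begin{theorem}[Avila--Resende]\label{thm:AR}
There are a complete one-switch track $\tau$ and a countable set $\mathcal H$ of mapping classes $h$, with $h\tau$ carried by $\tau$ as above and $h$ acting on $C$ by an element of $\mathrm{GL}_n(\Z)$, such that:
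\begin{enumerate}[(a)]
\item the cones $hC$ have disjoint interiors and cover $C$ up to a null set;
\item each $h$ equals $h'h_*$, where $h'\tau$ and $h_*\tau$ are carried by $\tau$ in the same way, and $h_*$ is fixed and has positive incidence matrix;
\item $\sum_{h\in\mathcal H}\|h\|^{s_0-n}<\infty$ for some $s_0>0$.
\end{enumerate}
\end{theorem}

This is the Markov map with exponential tails constructed in \cite{AR}, for the principal stratum. The elements of $\mathcal H$ are loops of Rauzy induction ending in a fixed positive loop. Part (c) is the tail estimate for the roof function, which rests on \cite[Theorem~4.2]{AR}. See \cite{BL,Gadre} for the translation into train tracks.

Let $\mathcal S$ be the set of nonempty products of elements of $\mathcal H$. For a cone $V\subset C$, let $\PP(V)$ be the volume of its intersection with the unit ball, normalized by $\PP(C)=1$. By (b), $|w\mu|\asymp\|w\||\mu|$ for $w\in\mathcal S$ and $\mu\in C$. Hence
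\begin{equation}\label{eq:distortion}
\PP(wC)\asymp\|w\|^{-n},\qquad \PP(wV)/\PP(wC)\asymp\PP(V).
\end{equation}
Positive matrices contract the Hilbert metric, so the projective diameter of $wC$ tends to zero uniformly with the number of factors of $w$. Also $hC\setminus\{0\}\subset\Int C$. Applying (T4) to $h\tau$ gives
\begin{equation}\label{eq:nesting}
i(\mu,\nu)>0\qquad(0\ne\mu\in h_1h_2C,\quad 0\ne\nu\in\partial C,\quad h_1,h_2\in\mathcal H).
\end{equation}

Lift $\tau$ to the universal cover $\mathbb H^2$ of $X$. Let $d_b(w)$ be the distance between the ends of a lift of $w(b)$, and put $T_X(w)=\max_bd_b(w)$. Train paths are uniform quasi-geodesics, so distances along them add up with an error $O_X(1)$ for each concatenation. Thus
\begin{equation}\label{eq:size}
T_X(w)\asymp_X\|w\|,\qquad T_X(wh)\le\|h\|\,T_X(w).
\end{equation}
By (b), $d_b(w)\asymp T_X(w)$ for every $b$ and every $w\in\mathcal S$ with $T_X(w)$ large in terms of $X$. The constants in this last comparison do not depend on $X$.

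A \emph{$Q$-wall} is the kernel of a nonzero integral linear form of norm at most $Q$. A \emph{$Q$-cell} is the closure of a component of the complement of the $Q$-walls in $\Int C$. There are $O(Q^n)$ such walls and $O(Q^{n^2})$ such cells.

\begin{lemma}\label{lem:flat}
There are $c>0$ and $Q_0\ge1$, depending only on $g$, with the following property. Let $w\in\mathcal S$, with $T=T_X(w)$ large in terms of $X$. Then $\ell_X(w\mu)\asymp T|\mu|$ on $C$, and for every $Q$-cell $P$ with $Q\ge Q_0$ there is a linear form $a_P$ such that
\[
|\ell_X(w\mu)-a_P(\mu)|\le e^{-cQT}|\mu|\qquad(\mu\in P).
\]
For $w=1$ the same holds with the error $O_X(e^{-c_1Q}|\mu|)$, where $c_1=c_1(X)>0$.
\end{lemma}

\begin{proof}
Let $p=(p_j)_{j\in\Z}$ be a train path. A lift of its image under $w$ stays within $O_X(1)$ of an oriented geodesic. Project the two ends of the lift of $w(p_0)$ to this geodesic, and let $f(p)$ be the signed distance between the projections. Then $f(p)=d_{p_0}(w)+O_X(1)$, and $f$ is unchanged when $p$ is reversed. For an integral $\mu$, the length $\ell_X(w\mu)$ is the sum of $f$ over all passages of $\mu$ through a branch. This proves the first assertion.

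Suppose two paths agree for $|j|\le m$, where $m\ge1$. Their geodesics pass within $O_X(1)$ of two common points, one on each side of $w(p_0)$ and at distance $\gg mT$ from it. Their values of $f$ therefore differ by $O_X(e^{-c'mT})$, with $c'=c'(g)>0$. By homogeneity and continuity,
\[
\ell_X(w\mu)=\sum_qf_q\,\mu[q]+O_X(e^{-c'mT}|\mu|)\qquad(\mu\in C).
\]
Here $q$ runs over the unoriented train paths with $2m+1$ branches, the $f_q$ are constants, and $\mu[q]$ is the measure of the leaves following $q$.

The number $\mu[q]$ is the length of an intersection of $2m+1$ intervals, obtained by pulling the bands of $q$ back to its middle band. The endpoints of these intervals are integral linear forms in $\mu$ of norm $O(m)$. So $\mu[q]$ is linear on each $Q$-cell for some $m\asymp Q$. The proof for $w=1$ is the same, with $c'$ depending on $X$.
\end{proof}

Length is convex on $C$ by \cite[Appendix~A]{Mir04}. We need a quantitative form of strict convexity. For a function $F$ on $C$, put
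\[
\Delta F(\mu,\nu)=F(\mu)+F(\nu)-F(\mu+\nu).
\]

\begin{lemma}\label{lem:curved}
Let $Z$ be a hyperbolic metric with $\ell_Z(\mu)\le T|\mu|$ on $C$, where $T\ge1$. Let $\mu,\nu\in C$ have norm at most $1$, and let $M>0$. If $\Delta\ell_Z(\mu,\nu)\le e^{-MT}$, then $i(\mu,\nu)\ll1/M$.
\end{lemma}

\begin{proof}
Write $i_\gamma=i(\cdot,\gamma)$. We first show that, for every curve $\gamma$ and all $\mu,\nu\in C$,
\begin{equation}\label{eq:defect}
\Delta i_\gamma(\mu,\nu)\le O(e^{\ell_Z(\gamma)})\Bigl(\bigl(\ell_Z(\mu)+\ell_Z(\nu)\bigr)\,\Delta\ell_Z(\mu,\nu)\Bigr)^{1/2}.
\end{equation}
By homogeneity and density we may assume that $\mu,\nu$ are integer multiples of two distinct curves.

The standard collar of $\gamma$ has width $\gg e^{-\ell_Z(\gamma)/2}$. Any other simple closed geodesic that enters the collar crosses it monotonically, since otherwise a lift would cross its own translate along the axis of $\gamma$. Let $\chi$ be a smooth monotone function of the signed distance to $\gamma$ that rises from $0$ to $1$ inside the collar. Put $f(v)=|d\chi(v)|$ on the unit tangent bundle, with $f=0$ outside the collar. We can choose $\chi$ so that the supremum and the Lipschitz constant of $f$ are $O(e^{\ell_Z(\gamma)})$. The integral of $f$ along a simple closed geodesic $\alpha$ is $i(\alpha,\gamma)$.

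By (T1), smoothing the geodesic representatives of $\mu$ and $\nu$ gives a piecewise geodesic representative of $\mu+\nu$. Its length is $\ell_Z(\mu)+\ell_Z(\nu)$, and the integral of $f$ along it is $i_\gamma(\mu)+i_\gamma(\nu)$. Lift each component to its annular cover, with Fermi coordinates $(x,r)$ about the core geodesic. At unit speed,
\[
\dot x=\frac{\cos\phi}{\cosh r},\qquad 1-\dot x\gg\min(1,\phi^2+r^2),
\]
where $\phi$ is the angle with $\partial_x$. If $v$ is the velocity and $v^*$ is the unit tangent to the core at $(x,0)$, it follows that
\[
|f(v)-\dot xf(v^*)|\ll e^{\ell_Z(\gamma)}(1-\dot x)^{1/2}.
\]
Summed over the components, the integrals of $1-\dot x$ and $\dot xf(v^*)$ are $\Delta\ell_Z(\mu,\nu)$ and $i_\gamma(\mu+\nu)$. The Cauchy--Schwarz inequality gives \eqref{eq:defect}.

Now let $\mu,\nu$ be as in the statement, with $\iota=i(\mu,\nu)>0$. For $N\ge1$, choose integer points $\gamma_1,\gamma_2\in C$ within $O(1)$ of $N\mu$ and $N(\mu+\nu)$. By (T3),
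\[
\Delta i_{\gamma_1}(\mu,\nu)\ge N\iota-N\,i(\mu,\mu+\nu)-O(1),\qquad
\Delta i_{\gamma_2}(\mu,\nu)\ge N\,i(\mu,\mu+\nu)-O(1).
\]
For a suitable $N\asymp1/\iota$, one of these is at least $1$. The corresponding multicurve has $O(N)$ components and length $O(NT)$. Summing \eqref{eq:defect} over its components gives $\Delta\ell_Z(\mu,\nu)\ge e^{-O(T/\iota)}$, which proves the lemma.
\end{proof}

\section{Finite parametrization of length coincidences}\label{sec:param}

In this section implied constants may depend on $X$ and $Y$. We use the following consequence of Cramer's rule. If a linear form is at most $\eta$ in absolute value on a set of integer vectors of norm at most $H$ in $\R^m$, then its restriction to their span has norm at most $mH^{m}\eta$.

The convex function $F=\ell_X|_C$ is differentiable almost everywhere. Suppose $|\lambda|\le1$ and $\lambda$ is at distance at least $e^{-c_1Q/2}$ from the boundary of its $Q$-cell $P$. Convexity and Lemma~\ref{lem:flat} then give
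\begin{equation}\label{eq:gradient}
|dF_\lambda-a_P|\ll e^{-c_1Q/2}.
\end{equation}
The excluded points have volume $O(e^{-c_1Q/3})$. Put $K=(2n^2+2)^n$.

\begin{lemma}\label{lem:dioph}
For large $M$, the set of $\lambda\in C$ with $|\lambda|\le1$ such that
\[
|dF_\lambda(u)|\le\exp(-M^K)\quad\text{for some }u\in\Z^n\text{ with }0<|u|\le e^{\sqrt M}
\]
has volume $O(1/M)$.
\end{lemma}

\begin{proof}
We first claim that, uniformly for unit vectors $u\in\R^n$,
\begin{equation}\label{eq:sublevel}
\operatorname{vol}\{\lambda\in C:|\lambda|\le1,\ |dF_\lambda(u)|\le e^{-M}\}\ll M^{-1/2}.
\end{equation}
If $\lambda$ and $\lambda+su$ both lie in this set, then $\Delta F(\lambda,\lambda+su)\le2e^{-M}$ by convexity. Lemma~\ref{lem:curved} and (T2) give $|s|\,|\omega(\lambda,u)|\ll1/M$. The function $\omega(\cdot,u)$ is constant on lines parallel to $u$. The lines where its absolute value is at most $M^{-1/2}$ fill a slab of width $O(M^{-1/2})$. Every other such line meets the set in length $O(M^{-1/2})$. This proves \eqref{eq:sublevel}.

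For $0\le j\le n$, put $M_j=M^{(2n^2+2)^j}$. Let $U_j(\lambda)$ be the span of the integer vectors with $|u|\le e^{\sqrt M}$ and $|dF_\lambda(u)|\le e^{-M_j}$. These spaces decrease with $j$. If $U_n(\lambda)\ne0$, then $U_j(\lambda)=U_{j+1}(\lambda)\ne0$ for some $j<n$. Fix this $j$.

By \eqref{eq:gradient} there is $Q\asymp M_j$ such that $|dF_\lambda-a_P|\le e^{-2M_j}$ outside a set of volume $e^{-M_j}$, where $P$ is the $Q$-cell of $\lambda$. Let $U(P)$ be the span of the integer vectors with $|u|\le e^{\sqrt M}$ and $|a_P(u)|\le e^{-M_j}/2$. Then
\[
U_{j+1}(\lambda)\subset U(P)\subset U_j(\lambda),
\]
so the three spaces coincide. Fix a unit vector $u_P\in U(P)$, depending only on $P$. Cramer's rule gives $|dF_\lambda(u_P)|\le e^{-M_{j+1}/2}$. By \eqref{eq:sublevel}, summed over $P$, these $\lambda$ have volume $O(M_j^{n^2}M_{j+1}^{-1/2})=O(1/M_j)$.
\end{proof}

Call a pair $(v,v')$ of nonzero points of $C\cap\Z^n$ a \emph{coincidence} if
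\[
\ell_X(v)\le L,\qquad|\ell_X(v)-\kappa\ell_Y(v')|\le\exp(-L^\varepsilon).
\]
Since $\kappa\ge1$, this forces $|v|,|v'|,\kappa\ll L$.

\begin{proposition}\label{prop:param}
Let $\sigma>0$ satisfy $K\sigma<\varepsilon$ and $(2n^2K+1)\sigma\le1$. For large $L$ and every $\kappa\ge1$ there is a set $\mathcal A\subset\mathrm{GL}_n(\mathbb Q)$ such that:
\begin{enumerate}[(i)]
\item $\#\mathcal A\ll L^{2n^2K\sigma}$;
\item each $A\in\mathcal A$ is an integer matrix with entries $O(L^n)$ divided by a positive integer;
\item apart from $O(L^{n-\sigma})$ values of $v$, every coincidence satisfies $v'=Av$ for some $A\in\mathcal A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $M=L^\sigma$. Choose $Q\asymp M^K$ so that the errors in Lemma~\ref{lem:flat} for $X$ and $Y$, with $w=1$, and the error in \eqref{eq:gradient} are at most $e^{-3M^K}$. Write $a'_{P'}$ for the forms attached to $Y$. Discard a $Q$-cell $P$ if $|a_P(u)|\le e^{-2M^K}$ for some integer vector with $0<|u|\le e^{\sqrt M}$. By Lemma~\ref{lem:dioph}, the discarded cells have total measure $O(1/M)$. They are convex, so they contain $O(L^n/M+Q^{n^2}L^{n-1})$ integer points of norm $O(L)$.

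Let $P$ be a remaining cell and $P'$ any cell. Let $W\subset\R^n\times\R^n$ be the span of the coincidences in $P\times P'$. The form $a_P(x)-\kappa a'_{P'}(x')$ has norm at most $L^{O(1)}e^{-3M^K}$ on $W$. If $W$ met $\R^n\times\{0\}$ nontrivially, the intersection would contain a nonzero integer vector of norm $L^{O(1)}$, and $P$ would have been discarded. So $W$ projects injectively to the second factor.

If the first projection is not onto, then $P\times P'$ contributes $O(L^{n-1})$ values of $v$. Otherwise $W$ is the graph of an invertible matrix $A$. This matrix is determined by $n$ coincidences, which gives (ii). There are $O(Q^{2n^2})$ pairs of cells, and (i) and (iii) follow.
\end{proof}

\section{Linear maps in the equal-length locus and rigidity}\label{sec:rigidity}

There are finitely many isometries $\psi:X\to Y$, and they act piecewise linearly. We can therefore divide $C$ into finitely many convex polyhedral cones $D$, called \emph{domains}, such that each $\psi$ either maps $D$ linearly into $C$ or maps $\Int D$ outside $C$. A matrix is \emph{isometric on $D$} if it is a positive multiple of one of these linear maps. For $A\in\mathrm{GL}_n(\R)$, put
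\[
E(A,Q)=\{\lambda\in C\cap A^{-1}C:\ |\ell_X(\lambda)-\ell_Y(A\lambda)|\le e^{-Q}|\lambda|\}.
\]
For large $Q$ we have $|A\lambda|\asymp_{X,Y}|\lambda|$ on this cone.

By Theorem~\ref{thm:AR}, almost every $\lambda\in C$ has \emph{digits} $h_1,h_2,\ldots\in\mathcal H$, determined by the conditions $\lambda\in w_jC$, where $w_j=h_1\cdots h_j$. For a large integer $t$, let $j(t)$ be the least $j$ with $T_X(w_j)\ge e^t$. A cone is \emph{$\eta$-dense} if it comes within $\eta$ of every unit vector of $C$. Given a cone $E\subset C$, we call $t$ \emph{$(R,\eta)$-good for $(\lambda,X,E)$} if, for $j=j(t)$,
\[
\|h_j\|,\ \|h_{j+1}\|,\ \|h_{j+2}\|\le R\qquad\text{and}\qquad C\cap w_j^{-1}E\ \text{ is $\eta$-dense}.
\]
In that case $e^t\le T_X(w_j)\le Re^t$, by \eqref{eq:size}.

\begin{theorem}\label{thm:rigidity}
For every $R$ there are an integer $b\ge1$ and $\eta>0$, depending only on $g$ and $R$, such that the following holds when $t$ is large in terms of $X,Y,R$. Let $A$ be a positive multiple of an invertible integer matrix with entries at most $\exp(e^{t/2})$ in absolute value. Let $D$ be a domain, $E\subset D\cap E(A,e^{2t})$ a cone, and $\lambda\in E$. Suppose that $t$ and $t+2b$ are $(R,\eta)$-good for $(\lambda,X,E)$, and that $t+b$ is $(R,\eta)$-good for $(A\lambda,Y,AE)$. Then $A$ is isometric on $D$.
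\end{theorem}

\begin{proof}
We choose $b$ in Step~1. If no $\eta$ works, there is a sequence of counterexamples with $\eta\to0$. The surfaces may vary along it, and in each term we may take $t$ as large as we wish in terms of $X,Y$. We do so, and in particular we arrange that the constants below that depend on $X,Y$ are at most $t$. We suppress the index and pass to subsequences freely. In this proof, implied constants are independent of the index. Put $T=e^t$, and call a quantity \emph{negligible} if it is $O(e^{-MT})$ for every fixed $M$.

Let $w^-,w',w$ be the words $w_j$ at the three good scales $t,t+b,t+2b$, in this order. Put
\[
F=\ell_X\circ w,\qquad F'=\ell_Y\circ w',\qquad B=w'^{-1}Aw,\qquad\Sigma=C\cap w^{-1}E.
\]
The last two formulas use the matrices of $w$ and $w'$. The function $G(\mu)=\ell_Y(Aw\mu)$ is convex on the convex hull of $\Sigma$, and it equals $F'(B\mu)$ when $B\mu\in C$. The difference $F-G$ is negligible on the unit vectors of $\Sigma$.

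\medskip\noindent\emph{Step 1: $B$ and $B^{-1}$ are bounded.}
We may assume that $\mu_0=w^{-1}\lambda$ lies in a fixed $Q_0$-cell $P$. Fix a closed convex cone $\Omega$ with nonempty interior and $\Omega\setminus\{0\}\subset\Int P$. We claim that
\begin{equation}\label{eq:Gflat}
|G(\mu)-a_P(\mu)|\ll e^{-cT_X(w)}|\mu|\qquad(\mu\in\Omega+\R_{\ge0}\mu_0).
\end{equation}
By Lemma~\ref{lem:flat} this bound holds on $\Sigma\cap P$, which contains $\mu_0$. Since $\eta\to0$, the convex hull of $\Sigma\cap P$ contains $\Omega$. Convexity gives the upper bound for $H=G-a_P$. For the lower bound, take a unit vector $x\in\Sigma$ well inside $\Omega$, so that $x-s\mu\in\Omega$ for a fixed $s>0$ and all unit vectors $\mu$. Then $sH(\mu)\ge H(x)-H(x-s\mu)$.

By goodness of $t+b$, the point $B\mu_0$ lies in a cone $hh'C$ with $\|h\|,\|h'\|\le R$. There are finitely many such cones. Suppose that $B\Omega\not\subset C$. Then $B\nu\in\partial C$ for some nonzero $\nu\in\Omega+\R_{\ge0}\mu_0$. Rescale so that $|B\mu_0|=|B\nu|=1$. By \eqref{eq:nesting} and compactness, $i(B\mu_0,B\nu)\ge\iota$ for some $\iota=\iota(g,R)>0$.

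On the other hand, \eqref{eq:Gflat} and Lemma~\ref{lem:flat} give $|\mu_0|,|\nu|\ll1$, and hence $\Delta F'(B\mu_0,B\nu)\le e^{-cT_X(w)/2}$ eventually. Lemma~\ref{lem:curved} yields
\[
i(B\mu_0,B\nu)\le c_2\,T_Y(w')/T_X(w)\le c_2Re^{-b},
\]
where $c_2$ depends only on $g$. We choose $b$ with $c_2Re^{-b}<\iota$. Then $B\Omega\subset C$, and \eqref{eq:Gflat} gives $|B\mu|\ll|\mu|$ on $\Omega$. So $B$ is bounded.

The same argument, with $X$ and $Y$ interchanged and at the scales $t+b$ and $t$, shows that $B^-=(w^-)^{-1}A^{-1}w'$ is bounded. Since $\det(B^-B)=\pm1$, the matrix $B^{-1}$ is bounded too. We may assume that $B\to B_\infty\in\mathrm{GL}_n(\R)$. Put $U=\Int\Omega$. Then $B_\infty U\subset\Int C$. Also $wU\subset\Int D$, because $D$ is convex and contains $w\Sigma$.

\medskip\noindent\emph{Step 2: $B$ is a scalar multiple of $B_\infty$.}
Fix $Q\ge Q_0$ and put $\vartheta=e^{-cQT}$. Let $a_P$ and $a'_{P'}$ be the forms of Lemma~\ref{lem:flat} for $F$ and $F'$ on the $Q$-cells. If $U\cap P\cap B_\infty^{-1}P'$ has interior, it contains a fixed ball that $B$ eventually maps into $P'$. The cone $\Sigma$ becomes dense in this ball, so
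\begin{equation}\label{eq:forms}
a_P-a'_{P'}\circ B=O(\vartheta).
\end{equation}
If two cells $P_1,P_2$ share a facet in the wall $\ker\xi$, then $a_{P_1}$ and $a_{P_2}$ both approximate $F$ on that facet. Hence $a_{P_1}-a_{P_2}=J\xi+O(\vartheta)$ for some $J\in\R$. Call the wall \emph{visible} if $|J|\ge\vartheta^{1/2}$ for some facet in it that meets $U$. We may assume that these walls and facets are the same along the sequence.

Take a generic point $y\in U$ of such a facet. If $B_\infty y$ were on no $Q$-wall, then \eqref{eq:forms} would give $J=O(\vartheta)$. So $B_\infty\ker\xi$ is a $Q$-wall $\ker\xi'$. Applying \eqref{eq:forms} on its two sides gives
\[
J\xi=J'\,\xi'\circ B+O(\vartheta)
\]
for some $J'$. The lines spanned by $\xi$ and $\xi'\circ B$ thus make an angle $O(\vartheta^{1/2})$. By the hypothesis on $A$, the form $\xi'\circ B$ is proportional to an integral form of norm $\exp(O(\sqrt T))$. A nonzero angle would be at least $\exp(-O(\sqrt T))$, so the angle is zero. Therefore $B_\infty^{-1}B$ preserves every visible wall. As it tends to the identity, it also preserves both sides of each of them.

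Let $x\in U$ be a unit vector as in (T5) that lies on no rational hyperplane. Let $V(x)$ be the closed chamber of the arrangement of visible walls that contains $x$. On the convex set $V(x)\cap U$, the function $F$ is within $O(\vartheta^{1/2}|\mu|)$ of a single linear form. By Lemma~\ref{lem:curved}, eventually $i(x,y)\ll1/Q$ for all unit vectors $y\in V(x)\cap U$, with a constant independent of $Q$. By (T5) and convexity, $V(x)$ lies in any prescribed conical neighbourhood of $x$ once $Q$ is large. By Brouwer's theorem it then contains an eigenvector of $B_\infty^{-1}B$.

Apply this to $n+1$ such points $x$ in general position, with one large $Q$. The matrix $B_\infty^{-1}B$ has $n+1$ eigenvectors in general position, so it is scalar. Thus $B=sB_0$, where $B_0$ is a fixed rational matrix and $s\asymp1$ is positive. Now \eqref{eq:forms} holds for every fixed $Q$, and $B^{-1}P'=B_\infty^{-1}P'$. Hence
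\begin{equation}\label{eq:negligible}
F(\mu)-sF'(B_0\mu)\ \text{ is negligible for every }\mu\in U.
\end{equation}

\medskip\noindent\emph{Step 3: construction of a homeomorphism.}
By (T1), Lemma~\ref{lem:curved} and \eqref{eq:negligible}, rational points $\mu,\nu\in U$ satisfy
\[
i(\mu,\nu)=0\quad\Longleftrightarrow\quad i(B_0\mu,B_0\nu)=0.
\]
If $\alpha\in U$ is a curve, then $B_0\alpha$ is a multiple of a curve. Otherwise, a small change in the weights of its components gives a rational $\mu\in U$, not proportional to $\alpha$, such that $B_0\mu$ and $B_0\alpha$ have the same support. Then $\mu$ is disjoint from every rational point of $U$ that is disjoint from $\alpha$, including $\alpha$ itself. But $\mu$ has a component other than $\alpha$, and some curve $\beta$ crosses that component and misses $\alpha$. The union of $\alpha$ with a small rational multiple of $\beta$ lies in $U$, which is a contradiction. So $B_0$ induces an injection, preserving disjointness, from the curves in $U$ to the curves on $S$.

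Aramayona--Leininger \cite[Theorem~1.1]{AL} prove that every finite set of curves on $S$ lies in a finite \emph{rigid} set. This means that every injection of the larger set into the set of curves that preserves disjointness is induced by a homeomorphism of $S$. Choose a rigid set $\mathfrak X$ that contains:
\begin{itemize}
\item the set $\mathcal C_0$ of (T6);
\item for each $\alpha\in\mathcal C_0$, a curve meeting $\alpha$ once, and both smoothings of the crossing;
\item $n+1$ curves of $C$ in general position.
\end{itemize}
Choose $u\in\mathcal S$ with $uC\setminus\{0\}\subset U$. If $u^m\alpha\in C$ and $\beta$ is disjoint from $\alpha$, then $u^{m+1}\beta\in C$ by (T4). The curve complex is connected, so $u^m\mathfrak X\subset U$ for some fixed $m$. Replace $\mathfrak X$ by $u^m\mathfrak X$, and put $\mathcal C_1=u^m\mathcal C_0$. General position is preserved, since $u$ is linear on $C$. We obtain a fixed homeomorphism $\varphi$ and numbers $c_\alpha>0$ with
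\begin{equation}\label{eq:phi}
B_0\alpha=c_\alpha\,\varphi(\alpha)\qquad(\alpha\in\mathfrak X).
\end{equation}

\medskip\noindent\emph{Step 4: $F(\alpha)-F'(\varphi\alpha)$ is negligible for $\alpha\in\mathcal C_1$.}
Let $\beta\in\mathfrak X$ be the chosen curve meeting $\alpha$ once. By (T1), $j\alpha+\beta$ is the curve $\alpha^j\beta$ for $j\ge0$, with suitable orientations. In particular $\alpha+\beta\in\mathfrak X$. The point
\[
B_0(\alpha+\beta)=c_\alpha\varphi\alpha+c_\beta\varphi\beta
\]
has intersection numbers $c_\beta$ and $c_\alpha$ with $\varphi\alpha$ and $\varphi\beta$. It is a multiple of $\varphi(\alpha+\beta)$, which meets each of them once. Hence $c_\alpha=c_\beta$. Put
\[
\Delta_j=\Delta F(\alpha,j\alpha+\beta),\qquad\Delta'_j=\Delta F'(\varphi\alpha,j\varphi\alpha+\varphi\beta).
\]
For fixed $j$, the difference $\Delta_j-sc_\alpha\Delta_j'$ is negligible by \eqref{eq:negligible}, while $\Delta_j\ge e^{-O(T)}$ by Lemma~\ref{lem:curved}. So the logarithms of $\Delta_{j+1}/\Delta_j$ and $\Delta'_{j+1}/\Delta'_j$ differ negligibly.

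Let $a=F(\alpha)$. Diagonalize the holonomy of $\alpha$ in $\mathrm{SL}_2(\R)$. Since the axes of $\alpha$ and $\beta$ cross, the product of the diagonal entries of $\beta$ is $k^2$ for some $k>1$. Taking traces gives
\[
F(j\alpha+\beta)=x(y_0+ja),\qquad x(y)=2\operatorname{arccosh}\bigl(k\cosh(y/2)\bigr),
\]
where $|y_0|\le F(\beta)\ll T$. Uniformly in $k$, for $y\ge2$,
\[
1-x'(y)^2=\frac{1-k^{-2}}{\cosh^2(y/2)-k^{-2}},\qquad
1-x'(y)=2(1-k^{-2})e^{-y}\bigl(1+O(e^{-y})\bigr).
\]
Now $\Delta_j$ is the integral of $1-x'$ over $[y_0+ja,\,y_0+(j+1)a]$, and $a\gg T$. Given $M$, a large fixed $j$ therefore satisfies
\[
\log(\Delta_{j+1}/\Delta_j)=-F(\alpha)+O(e^{-MT}).
\]
The same formula holds for $\Delta_j'$ and $F'(\varphi\alpha)$. This proves the claim.

\medskip\noindent\emph{Step 5: the mapping class $\psi=w'\varphi w^{-1}$ contains an isometry $X\to Y$.}
The branches of $\tau$ generate $\pi_1S$. Let $\rho,\rho':\pi_1S\to\mathrm{SO}_0(2,1)$ be the holonomy representations of $w^*X$ and $(w'\varphi)^*Y$. Place the origin of $\mathbb H^2$ at a lift of the switch. The generators then move the origin by $O(T)$, so their matrices have entries $e^{O(T)}$.

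Discrete faithful representations form a union of components of the representation variety \cite{Goldman}, and hence a closed semialgebraic set. On pairs of them consider
\[
\Phi_1=\sum_{\alpha\in\mathcal C_1}\bigl(\operatorname{tr}\rho(\alpha)-\operatorname{tr}\rho'(\alpha)\bigr)^2,\qquad
\Phi_2=\inf_{I\in\operatorname{Isom}\mathbb H^2}\sum_e\bigl\|I\rho'(e)I^{-1}\rho(e)^{-1}-1\bigr\|^2,
\]
where $e$ runs over the generators and their inverses. Both functions are semialgebraic. Both are continuous, the second because conjugation acts properly. By (T6), $\Phi_2$ vanishes wherever $\Phi_1$ does. The \L ojasiewicz inequality \cite[Proposition~2.6.2 and Theorem~2.6.6]{BCR} bounds a fixed power of $\Phi_2$ by $\Phi_1$ times a fixed polynomial in the matrix entries. By Step~4, $\Phi_1$ is negligible. After conjugating $\rho'$, we may thus assume that every $\rho'(e)\rho(e)^{-1}-1$ is negligible.

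Let $\gamma\in\mathcal C_0$. Choose $z\in\pi_1S$ such that $\rho(z)$ is a deck transformation of $X$ that represents $\gamma$ and moves the origin $o$ by $O_X(1)$. Embed $w\tau$ in the fibred neighbourhood of $\tau$, with the same switch. Its lift cuts $\mathbb H^2$ into discs, each bounded by $O(1)$ edges of diameter $O(T)$. The boundaries of the discs meeting the segment $[o,\rho(z)o]$ contain a simple edge path from $o$ to $\rho(z)o$. This path stays within $O(T)$ of $o$, and its vertices lie in one orbit of the deck group. So $z=e_1\cdots e_N$ with $N\le e^{O(T)}$, and every prefix $z_l=e_1\cdots e_l$ has $\|\rho(z_l)^{\pm1}\|\le e^{O(T)}$. The identity
\[
\rho'(z)\rho(z)^{-1}=\prod_{l=1}^N\rho(z_{l-1})\,\bigl(\rho'(e_l)\rho(e_l)^{-1}\bigr)\,\rho(z_{l-1})^{-1}
\]
shows that $\rho'(z)\rho(z)^{-1}-1$ is negligible. Hence eventually $|\ell_X(\gamma)-\ell_Y(\psi\gamma)|\le e^{-T}$. The length spectrum of $Y$ is closed and discrete, and $t$ is large in terms of $X,Y$, so the two lengths are equal. By (T6), $\psi$ is represented by an isometry.

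Finally, \eqref{eq:phi} gives $A(w\alpha)=sc_\alpha\,\psi(w\alpha)\in C$ for $\alpha\in\mathfrak X$, and $w\alpha\in\Int D$. So $\psi$ maps $D$ into $C$ by a matrix $\Psi$. The matrix $\Psi^{-1}A$ has $n+1$ eigenvectors in general position, with positive eigenvalues. Thus $A$ is isometric on $D$, which is a contradiction.
\end{proof}

\section{Non-isometric families}\label{sec:count}

Theorem~\ref{thm:rigidity} says that a non-isometric map cannot nearly preserve length on a set that looks dense at three suitable scales. We now turn this into a bound for the measure of the set.

\begin{proposition}\label{prop:measure}
There is $\theta=\theta(g)\in(0,1)$ such that the following holds when $Q$ is large in terms of $X,Y$. Let $A$ be a positive multiple of an invertible integer matrix with entries at most $\exp(Q^{1/8})$ in absolute value. Suppose that $A$ is not isometric on the domain $D$, and put $E=D\cap E(A,Q)$. Then
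\[
\min\{\PP(E),\PP(AE)\}\le Q^{-\theta}.
\]
\end{proposition}

\begin{proof}
Put $t_0=\frac14\log Q$ and $\mathcal I=\Z\cap[t_0,2t_0]$. The incidence matrices are positive, so $\|w_j\|\ge2^j$. By \eqref{eq:size}, $j(t)+2\le5t_0$ for $t\in\mathcal I$, and an index $j$ equals $j(t)$ for at most $1+\log\|h_j\|$ values of $t$.

Let $Z_j=3(1+\log\|h_j\|)$ if $\|h_j\|>R$, and let $Z_j=0$ otherwise. The bound on the three digits fails for at most $\sum_{j\le5t_0}Z_j$ values of $t\in\mathcal I$, as we see by charging $t$ to the largest of the three. By \eqref{eq:distortion}, the expectation of $e^{s_0Z_j/3}$, conditional on the earlier digits, is at most
\[
1+O\Bigl(\sum_{\|h\|>R}\|h\|^{s_0-n}\Bigr).
\]
By Theorem~\ref{thm:AR}(c), we can fix $R=R(g)$ so that this is at most $e^{s_0/3000}$. Markov's inequality then gives
\begin{equation}\label{eq:digits}
\PP\Bigl(\sum_{j\le5t_0}Z_j>\frac{t_0}{100}\Bigr)\le e^{-s_0t_0/600}.
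\end{equation}

Let $b,\eta$ be given by Theorem~\ref{thm:rigidity} for this $R$. The cones of long words are uniformly small and cover almost all of $C$. So there are $r$ and a finite set $\mathcal W$ of words with $r$ digits with the following property: if a cone is not $\eta$-dense, it misses $uC\setminus\{0\}$ for some $u\in\mathcal W$.

Call an index $j$ \emph{sparse} for $\lambda$ if $C\cap w_j^{-1}E$ is not $\eta$-dense. This depends only on the first $j$ digits. By \eqref{eq:distortion}, after a sparse index the next $r$ digits exclude $\lambda$ from $E$ with conditional probability at least some $p=p(g)>0$. Select sparse indices successively, at least $r$ apart. We obtain
\begin{equation}\label{eq:sparse}
\PP(\lambda\in E\text{ and $\lambda$ has at least $m$ sparse indices})\le(1-p)^{\lfloor m/r\rfloor}.
\end{equation}
Take $m=t_0/(100(1+\log R))$. By \eqref{eq:digits} and \eqref{eq:sparse}, there is $\theta=\theta(g)\in(0,1)$ such that, for all $\lambda\in E$ outside a set of measure $Q^{-2\theta}$, all but $t_0/50$ elements of $\mathcal I$ are good for $(\lambda,X,E)$. The same holds for $Y$ and $AE$.

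Suppose that $\PP(E)$ and $\PP(AE)$ both exceed $Q^{-\theta}$. Since $|A\lambda|\asymp_{X,Y}|\lambda|$ on $E$, cones $V\subset E$ satisfy
\[
\PP(AV)/\PP(AE)\asymp_{X,Y}\PP(V)/\PP(E).
\]
So there is $\lambda\in E$ such that neither $\lambda$ nor $A\lambda$ is exceptional. For large $Q$ we can then find $t,t+b,t+2b\in\mathcal I$ that are good as required in Theorem~\ref{thm:rigidity}. We have $e^{2t}\le Q$ and $Q^{1/8}\le e^{t/2}$, so that theorem applies. It shows that $A$ is isometric on $D$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Implied constants may now depend on $X,Y,\varepsilon$, and we may assume that $L$ is large. The mapping class group acts minimally on the compact space of projective measured laminations \cite{FLP}. So finitely many translates of $C$ cover $\ML$. We may replace $X$ and $Y$ by finitely many pullbacks. It then suffices to bound the number of $v$ occurring in coincidences $(v,v')$ in which $v,v'$ are curves and $v'$ is not an isometric image of $v$.

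Put
\[
\sigma_1=\min\Bigl\{\frac\varepsilon2,\frac1{4n^2}\Bigr\},\qquad Q=L^{\sigma_1},\qquad\sigma=\frac{\sigma_1\theta}{4n^2K}.
\]
Apply Proposition~\ref{prop:param} with this $\sigma$. Fix $A\in\mathcal A$ and a domain $D$, and consider the coincidences with $v\in D$ and $v'=Av$. If $\kappa A$ is isometric on $D$, then $v'$ is a multiple of $\psi(v)$ for an isometry $\psi$. Both are curves, so they are equal and the pair is not counted. Assume therefore that $\kappa A$ is not isometric on $D$, and put $E=D\cap E(\kappa A,Q)$.

Choose $Q'\asymp Q$ so that the errors in Lemma~\ref{lem:flat} for $X$ and $Y$, with $w=1$, are at most $e^{-2Q}|\mu|$ on the $Q'$-cells. Divide $D\cap A^{-1}C$ into the $O(Q^{2n^2})$ convex cones
\[
V=D\cap P\cap A^{-1}P',
\]
where $P,P'$ are $Q'$-cells. If the points $v\in V$ of our coincidences do not span $\R^n$, there are $O(L^{n-1})$ of them. If they do, Cramer's rule shows that $a_P-\kappa a'_{P'}\circ A$ has norm at most $L^{O(1)}e^{-2Q}$. As $\kappa A$ has norm $L^{O(1)}$, this gives $V\subset E$.

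In the second case, the number of $v$ is $O(L^n\PP(V)+L^{n-1})$. Counting the points $v'\in AV$ instead, it is also $O(L^n\PP(AV)+L^{n-1})$. Summing over $V$ and applying Proposition~\ref{prop:measure} to $\kappa A$, we find that $A$ and $D$ contribute
\[
\ll L^n\min\{\PP(E),\PP(AE)\}+Q^{2n^2}L^{n-1}\ll L^{n-\sigma_1\theta}.
\]
Since $\#\mathcal A\ll L^{\sigma_1\theta/2}$, the total is $O(L^{n-\sigma}+L^{n-\sigma_1\theta/2})$. No estimate depended on $\kappa$. The theorem follows with $\delta=\sigma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (ii) is Theorem~\ref{thm:main} with $\kappa=\varepsilon=1$.

For (i), the fixed set in $\ML$ of an isometry $\psi$ of $X$ is a finite union of polyhedral cones. If it has interior, it contains a translate of $\mathcal C_0$, as in Step~3 above. By (T6), $\psi$ then fixes every point of Teichm\"uller space, and hence every curve. So only $O(L^{n-1})$ curves of length at most $L$ have an orbit of size less than $m_X$. By Theorem~\ref{thm:main} with $Y=X$, all but $O(L^{n-\delta})$ curves of length at most $L$ have a length that is attained exactly $m_X$ times. Now apply \eqref{eq:EMM} and decrease $\delta$ if necessary.

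Two surfaces with the same set of simple lengths have the same genus by (i). They are then isometric by (i) and (ii).
\end{proof}

\begin{remark}[The role of curvature]
The analogue of Corollary~\ref{cor:main}(i) fails on the square flat torus. It has $\asymp L^2$ homotopy classes of simple closed geodesics of length at most $L$, but only $o(L^2)$ distinct lengths, because sums of two squares have density zero.
\end{remark}

\begin{remark}[What is not proved]
Theorem~\ref{thm:main} gives no uniform bound for the multiplicities of the exceptional lengths, so it does not prove Rivin's conjecture itself. The number $\eta$ in Theorem~\ref{thm:rigidity} comes from a compactness argument, and we do not obtain a numerical value for $\delta$.
\end{remark}

\end{document}
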